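\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\CLE}{\mathrm{CLE}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\real}{Re}

\begin{document}
\title[Non-bipartite double-dimer loops]{On the scaling limit of non-bipartite double-dimer loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study double-dimer loops on the Fisher lattice in its gaseous phase. For periodic edge weights that are close to uniform and have threefold rotational symmetry, we show that the loops converge to the conformal loop ensemble $\CLE_6$. On large tori, the law of the number and homology class of the non-contractible loops is asymptotically independent of the weights. Both results follow from a universality theorem for critical site percolation on the triangular lattice: its scaling limit is unchanged by any sufficiently weak finite-range interaction that is invariant under color reversal and rotation by $2\pi/3$. No integrability or positive association is assumed. In particular, Cardy's formula and convergence to $\CLE_6$ hold for the Ising model on this lattice at all sufficiently high temperatures.
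\end{abstract}
\maketitle

\section{Introduction}

In the dimer model one samples a perfect matching of a weighted graph, with probability proportional to the product of its edge weights. The symmetric difference of two independent samples is a collection of disjoint simple loops, the \emph{double-dimer loops}. In the plane or on a torus, Pfaffians give the partition function and all local statistics. They say much less about the loops.

\subsection{Loops on bipartite and non-bipartite lattices}

On the square lattice the topological statistics of the loops converge to those of $\CLE_4$ \cite{Ken,Dub,BC}. Kenyon, Sun and Wilson \cite{KSW} found the limiting law of the total winding around a torus for critical bipartite lattices. On a non-bipartite lattice the loops have no orientation, and their computation gives only the winding modulo $2$. It does not determine how many loops wind around the torus, or what the loops look like.

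Consider a gaseous phase in which all four winding classes modulo $2$ remain likely. The loops are then expected to behave like the interfaces of critical percolation, whose scaling limit is $\CLE_6$ \cite{Smi,CN,CN2}. (For dimers on the triangular lattice, we know this prediction as a question of Kenyon.) We prove the prediction in a part of the gaseous phase of the Fisher lattice, the main non-bipartite example of \cite{KSW}.

\subsection{The Fisher lattice and percolation}\label{ss:fisher}

Let $\T=\mathbb Z+e^{\pi i/3}\mathbb Z$ be the triangular lattice. The Fisher lattice is obtained from the dual honeycomb by replacing each vertex with a small triangle. The edges between triangles form a reference matching. Any matching is determined by the reference edges it omits, and these are the interfaces of a $\pm1$ spin configuration on $\T$ \cite{Fis}. The double-dimer loops follow the interfaces of the \emph{product} of two such configurations.

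Give the reference edges weight $e^{2\beta}$ and the others weight $1$. The spins then form the Ising model at inverse temperature $\beta$, which is critical at $e^{2\beta}=\sqrt3$. At $\beta=0$ the spins and their product are both critical site percolation. Already for a single Ising model, it is a well-known conjecture that the interfaces have the percolation scaling limit at temperatures above the critical one \cite{SmiICM,BCM}.

Smirnov's proof of Cardy's formula uses an exact color-switching identity, which an interaction destroys. His theorem has been extended to models built to retain such an identity \cite{CL}, and to certain local transformations of percolation that preserve long connections \cite{CNS}. Macroscopic loops are known to exist in a range of models near percolation \cite{CGHP}. Recent convergence theorems for other critical models \cite{DKLM,ADHLM} go through the integrable six-vertex model. Stability under general weak interactions has been proved for critical Ising and bipartite dimer models \cite{GM,GMT} by expanding around free fermions, a tool that percolation lacks. We know of no earlier stability theorem for the percolation scaling limit.

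\subsection{Statement of results}

Let $B_r(x)$ be the closed lattice hexagon of graph radius $r$ around $x\in\T$, and let $B_r\equiv B_r(0)$. The interfaces of a coloring cross the boundary of a hexagon $B$ at its bichromatic edges, and join these edges in pairs inside $B$. We call this the \emph{pairing} of $B$.

\subsubsection{Influence of a small region}

A change of colors in $B_r$ affects the pairing of $B_R$ only if four interfaces cross the annulus between them. In percolation this has probability about $(r/R)^{5/4}$. To sum over all positions of the small hexagon one needs an exponent larger than $2$. Symmetry supplies the missing cancellation. Let $G$ be the group of order six generated by color reversal and rotation by $2\pi/3$.

\begin{Thm}\label{t:influence}
There are absolute constants $\delta,C>0$ such that the following holds for every $\Lambda>1$, all $r\ge r(\Lambda)$, and $r<R\le\Lambda r$. Consider critical percolation in $B_R$ with arbitrary fixed colors on $\partial B_R$. For any $[0,1]$-valued function $f$ of the pairing of $B_R$, and any colorings $\eta,\eta'$ of $B_r$,
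\[
\Big|\sum_{g\in G}\E[f\mid g\eta]-\sum_{g\in G}\E[f\mid g\eta']\Big|\le C\,(r/R)^{2+\delta}.
\]
\end{Thm}

\subsubsection{Stability of the scaling limit}

Fix integers $q,n\ge1$. Each site carries a spin in $\{\pm1\}^q$, whose coordinates we call \emph{layers}. Its \emph{color} is the product of the coordinates, and \emph{loops} are interfaces between colors. A \emph{symmetric potential} is a real function $V$ of the spins in $B_{2n}$ that is invariant under reversal of any one layer and under rotation by $2\pi/3$. Write $V_x$ for its translate to $x$, and $\PP_V$ for the Gibbs measure with weights
\[
\exp\Big\{\sum_{x\in n\T}V_x\Big\}.
\]
Every periodic finite-range interaction with these symmetries has this form for some $n$. Under $\PP_0$ the colors are critical percolation. We consider three geometries of size $L$:
\begin{itemize}
\item a torus $\T/\Gamma$, where $\Gamma\subseteq n\T$ has shortest vector of length $L$ and the area is $O(L^2)$; we sum over periodic and antiperiodic conditions for each layer;
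\item a domain $LD$, where $D$ is a Jordan domain with $C^1$ boundary; all spins outside $LD$ are \emph{frozen} to $(+1,\dots,+1)$;
\item the plane, where we consider only the loops and paths contained in $B_L$.
\end{itemize}
The distance between two curves is the uniform distance up to reparametrization.

\begin{Thm}\label{t:stable}
There are an absolute constant $c>0$ and $\varepsilon=\varepsilon(q,n)>0$ with the following property. Let $V$ be a symmetric potential with $|V|\le\varepsilon$. In each of the three geometries, $\PP_V$ and $\PP_0$ can be coupled so that, with probability at least $1-CL^{-c}$:
\begin{enumerate}
\item[a.] There is a one-to-one correspondence between some of the loops of the two configurations, including all loops of diameter at least $CL^{1-c}$, in which corresponding loops are homotopic and within distance $CL^{1-c}$.
\item[b.] In the plane, every monochromatic path of diameter at least $CL^{1-c}$ in either configuration is within distance $CL^{1-c}$ of a path of the same color in the other.
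\end{enumerate}
Here $C$ depends only on $q$, $n$, and the domain $D$ or the bound on the area.
\end{Thm}

\subsubsection{Double-dimer loops and Ising interfaces}

\begin{Thm}\label{t:dimers}
For every $V$ as in Theorem~\ref{t:stable}, the loops in $LD$, scaled by $1/L$, converge in law to nested $\CLE_6$ in $D$. In the plane, crossing probabilities of conformal rectangles converge to Cardy's formula. On tori, the joint law of the number and homology class of the non-contractible loops is within $O(L^{-c})$ in total variation of its law at $V=0$. This applies in particular to:
\begin{enumerate}
\item[a.] double-dimer loops on the Fisher lattice, for all $n\T$-periodic edge weights that are invariant under rotation by $2\pi/3$ about $0$ and lie within $\varepsilon'(n)>0$ of $1$;
\item[b.] the Ising model on $\T$ for all $|\beta|\le\beta_0$, where $\beta_0>0$ is an absolute constant.
\end{enumerate}
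\end{Thm}

The constants $\varepsilon$ and $\beta_0$ are not explicit, and we do not reach the whole gaseous phase or dimers on the triangular lattice. Without rotational symmetry one expects a linear image of $\CLE_6$, which we do not prove.

The plan of interpolating between models and using symmetry to cancel pivotal contributions is due to Beffara \cite{Bef}, who identified the need for an estimate like Theorem~\ref{t:influence}. That lines can be neglected because the four-arm exponent exceeds $1$ is an idea from \cite{SSm}. The observables in Section~\ref{s:obs} extend that of Khristoforov and Smirnov \cite{KS} to several strands in an annulus; see also \cite{KSS}. The product \eqref{e:Psi} is familiar from multiple radial SLE \cite{Car}.

Section~\ref{s:prelim} collects background. Section~\ref{s:stable} deduces Theorems~\ref{t:stable} and~\ref{t:dimers} from Theorem~\ref{t:influence} by an induction on scales. The more technical proof of Theorem~\ref{t:influence} comes last. It is reduced to a statement about four strands in Section~\ref{s:four}, and that statement is proved in Section~\ref{s:obs}.

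\section{Preliminaries}\label{s:prelim}

\subsection{Loop configurations with defects}

Let $A$ be a finite union of triangles of $\T$, connected through shared edges. A \emph{configuration} on $A$ chooses in each triangle either no side or two sides. We join the midpoints of the chosen sides by a segment, and identify edges with their midpoints. An edge is a \emph{defect} if exactly one triangle of $A$ chooses it. The segments form disjoint loops and \emph{strands}, which are simple curves joining the defects in pairs. We use the uniform measure on configurations with a given even set of defects. It has the following elementary properties.

\begin{itemize}
\item[(L1)] Adding modulo $2$ a chain of segments from $e$ to $e'$ is a bijection between configurations with defect sets $X$ and $X\triangle\{e,e'\}$. In particular all even defect sets have the same number of configurations.
\item[(L2)] If triangles are revealed by following strands from defects, the configuration on the remaining triangles is conditionally uniform. It has a new defect at the tip of each unfinished strand.
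\item[(L3)] The measure is invariant under adding the small loop around an interior site. Consider a defect-free region that is simply connected, or is an annulus around an even number of defects. There the curves are the interfaces of a coloring whose interior sites are independent and fair.
\end{itemize}

\subsection{Arm estimates}

Let $\pi_j(a,b)$ be the percolation probability that $j$ disjoint monochromatic paths of alternating colors cross $B_b\setminus B_a$. Let $\pi_3^\angle(a,b)$ be the same probability for three paths in a lattice sector of opening $5\pi/3$. The one-arm exponent is positive, and the four- and six-arm exponents are $5/4$ and $35/12$ \cite{SW,Nol}. The three-arm exponent is $2$ in a half-plane, hence $6/5$ in the sector by conformal invariance \cite{SW,SSt}. We may therefore fix $\delta\in(0,1/20)$ such that, for $1\le a\le b$,
\begin{equation}\label{e:arms}
\pi_1\le C(a/b)^{2\delta},\qquad
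\pi_4,\ \pi_3^\angle\le C(a/b)^{1+2\delta},\qquad
\pi_6\le C(a/b)^{2+2\delta}.
\end{equation}

In a domain $LD$ we work only at scales below a small multiple of $L$, depending on $D$. At these scales the boundary is a graph of small slope, so constants below do not depend on $D$.

\begin{lem}\label{l:crude}
In percolation, with or without frozen sites outside $LD$, the probability that some recoloring of $B_a(x)$ changes the pairing of $B_b(x)$ is at most $C(a/b)^{1+2\delta}$.
\end{lem}

\begin{proof}
Four interfaces must cross $B_b(x)\setminus B_{a+1}(x)$. Let $d$ be the distance from $x$ to $\partial(LD)$. At radii below $d$ this requires four alternating arms. At radii above $C\max(a,d)$ the frozen sites lie in just one of the regions between consecutive crossing interfaces. Three other regions then contain alternating arms of unfrozen sites, and these lie in a lattice sector of opening $5\pi/3$. Multiply the two bounds from \eqref{e:arms}.
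\end{proof}

\subsection{Mixing}\label{ss:mixing}

Let $t:n\T\to[0,1]$. We call $\PP$ a \emph{$t$-measure on $B$} if, given all other spins, the unfrozen spins in $B$ have the Gibbs law with weights $\exp\{\sum_x t(x)V_x\}$.

For $\varepsilon$ small depending on $q$ and $n$, Dobrushin's uniqueness and comparison theorems \cite[Ch.~8]{Geo} give the following. Each $sV$ with $s\in[0,1]$ has a unique Gibbs measure $\PP_{sV}$ in the plane, and it inherits the symmetries of $V$. Suppose $r\ge10n$, $\PP$ is a $t$-measure on $B_{2r}(y)$, and $B_{3r}(y)$ has $t\equiv s$ and no frozen sites. Then
\begin{equation}\label{e:mixing}
\text{the marginals of $\PP$ and $\PP_{sV}$ on $B_r(y)$ differ by at most $Ce^{-r/C}$}
\end{equation}
in total variation, where $C=C(q,n)$.

\section{Stability of the scaling limit}\label{s:stable}

In this section we assume Theorem~\ref{t:influence}. We show that bounds like those of Lemma~\ref{l:crude} and Theorem~\ref{t:influence} also hold for the interacting model. If they hold below some scale, the interaction can be switched off in an annulus of that scale at small cost. The percolation bounds in the annulus then give them at the next scale.

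\subsection{The induction hypotheses}

Let $\G(B)$ be the set of bounded functions that depend on the spins in the interior of the hexagon $B$ only through its pairing. They may depend arbitrarily on all other spins. Note that $\G(B)\subseteq\G(B')$ when $B'\subseteq B$. Write $\osc f\equiv\sup f-\inf f$, and write $\E[f\mid B]$ for the conditional expectation given the spins in $B$.

Put $\theta\equiv\delta/4$ and $r_k\equiv r_0\Lambda^k$. Here $\Lambda$ is a large multiple of $8$, $r_0\ge10n$ is a large even integer, and the constants will be chosen in the order $\Lambda,r_0,\varepsilon$. Let $\Sigma_k$ be the union of the edges of the lattice $r_k\T$, so that $\Sigma_k\subseteq\Sigma_{k-1}$.

Call $J\subset\mathbb C$ \emph{$k$-thin} if, for $1\le d\le r\le r_k$, every disc of radius $r$ contains at most $A_0rd$ sites within distance $d$ of $J$. The absolute constant $A_0$ is taken large enough for the explicit sets used below. Call $t$ \emph{$k$-regular} if it is constant on each component of the complement of $J\cup\Sigma_k$, for some $k$-thin $J$. When there are frozen sites we require $J\supseteq\partial(LD)$. A $k$-regular function is $j$-regular for all $j\le k$.

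The group $G$ acts around any $x\in n\T$, with color reversal realized by reversing the first layer. Our two hypotheses are:
\begin{itemize}
\item[(A$_k$)] If $t$ is $k$-regular, $\PP$ is a $t$-measure on $B_{r_{k+1}}(x)$, and $f\in\G(B_{r_{k+1}/2}(x))$, then
\[\osc\E[f\mid B_{r_k}(x)]\le\Lambda^{-1-\theta}\osc f.\]
\item[(S$_k$)] If $\PP=\PP_{sV}$ in the plane, $x\in n\T$, and $f\in\G(B_{r_{k+1}/2}(x))$ is $G$-invariant around $x$, then
\[\osc\E[f\mid B_{r_k}(x)]\le\Lambda^{-2-2\theta}\osc f.\]
\end{itemize}
These bounds can be iterated. By the Markov property, the conditional law of the spins outside $B_{r_k}(x)$ does not depend on the spins in $B_{r_k/2}(x)$. Hence $\E[f\mid B_{r_k}(x)]\in\G(B_{r_k/2}(x))$. In the setting of (S$_k$) this function is also $G$-invariant.

\subsection{Switching off the interaction}

\begin{lem}\label{l:switch}
Assume \textup{(A$_j$)} and \textup{(S$_j$)} for all $j<k$. Let $M\subset n\T$ be covered by $N$ discs of radius $r_k$, and suppose $t_s\equiv(1-s\mathbf 1_M)t$ is $k$-regular for all $s\in[0,1]$. For each $y\in M$, suppose that $\PP$ is a $t$-measure on $B_{r_k}(y)$ and that $f\in\G(B_{r_k/2}(y))$. Let $\PP'\propto\exp\{-\sum_{y\in M}t(y)V_y\}\,\PP$. Then
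\[
|\E f-\E'f|\le C_1\,\varepsilon N r_k^{-\theta}\osc f,
\]
where $C_1$ depends only on $q,n,\Lambda,r_0$.
\end{lem}

\begin{proof}
Assume $\osc f=1$, and let $\PP^s\propto\exp\{-s\sum_{y\in M}t(y)V_y\}\,\PP$. This is a $t_s$-measure on each $B_{r_k}(y)$, and
\[
\frac{d}{ds}\E^sf=-\sum_{y\in M}t(y)\Cov^s(f,V_y).
\]
Fix $s$ and $y$, and let $d(y)\le r_k$ be the distance from $y$ to the set $J\cup\Sigma_k$ associated with $t_s$. We claim that
\begin{equation}\label{e:cov}
|\Cov^s(f,V_y)|\le C\varepsilon\,r_k^{-1-\theta}\,(1+d(y))^{-1-\theta}.
\end{equation}
For $k=0$ this is trivial. For $j<k$ put $u_j\equiv\E^s[f\mid B_{r_j}(y)]$. Then $\Cov^s(f,V_y)=\Cov^s(u_j,V_y)$, and iterating (A) gives
\[
\osc u_j\le(r_j/r_k)^{1+\theta}.
\]
If $d(y)\le3r_0$, the case $j=0$ proves \eqref{e:cov}.

Otherwise take the largest $j$ with $3r_j<d(y)$. If $B_{3r_j}(y)$ is frozen, the covariance vanishes. If not, it has no frozen sites and $t_s$ takes a constant value $s'$ on it. By \eqref{e:mixing} we may replace $\PP^s$ by $\PP_{s'V}$ in $\Cov^s(u_j,V_y)$, at cost $C\varepsilon e^{-r_j/C}\osc u_j$. Both $\PP_{s'V}$ and $V_y$ are $G$-invariant around $y$, so we may then replace $u_j$ by its average over $G$. Iterating (S) down to the scale $r_0$ bounds the resulting covariance by $\varepsilon(r_0/r_j)^{2+2\theta}\osc u_j$. Since $r_j\ge d(y)/(3\Lambda)$, this proves \eqref{e:cov}.

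For $d\ge1$, a disc of radius $r_k$ has at most $Cr_kd$ sites with $d(y)\le d$. The sum of \eqref{e:cov} over the disc is therefore at most $C\varepsilon r_k^{-\theta}$.
\end{proof}

\begin{prop}\label{p:induction}
The constants $\Lambda,r_0,\varepsilon$ can be chosen so that \textup{(A$_k$)} and \textup{(S$_k$)} hold for all $k\ge0$.
\end{prop}

\begin{proof}
Assume both statements for all $j<k$; there is nothing to assume when $k=0$. Let $0\le f\le1$, and consider the annulus $B_{r_{k+1}/4}(x)\setminus B_{3r_k}(x)$.

For (A$_k$), let $M$ consist of the sites of $n\T$ in those closed triangles of $r_k\T$ that lie in the annulus. Then $t_s$ is $k$-regular, with the same $J$ as $t$. For (S$_k$), let $M$ consist of all sites of $n\T$ in the annulus, and let $J$ be its boundary. In both cases Lemma~\ref{l:switch} applies to $\PP$ conditioned on any spin configuration $\eta$ in $B_{r_k}(x)$. It gives
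\begin{equation}\label{e:off}
\big|\E[f\mid\eta]-\E'[f\mid\eta]\big|\le CC_1\Lambda^2\varepsilon.
\end{equation}

Put $a\equiv5r_k$ and $b\equiv r_{k+1}/8$. No interaction term of $\PP'$ involves a site of $B_b(x)\setminus B_a(x)$. So under $\PP'$ the spins in this annulus, those inside it, and those outside it are independent, and the unfrozen spins in the annulus are uniform. Also $f\in\G(B_b(x))$. By Lemma~\ref{l:crude}, the oscillation of $\E'[f\mid\eta]$ in $\eta$ is at most $C\Lambda^{-1-2\delta}$.

In the setting of (S$_k$) we have $\E[f\mid\eta]=\frac16\sum_g\E[f\mid g\eta]$. Since $M$ is symmetric, the $\PP'$-law of the spins in $B_a(x)$ given $g\eta$ is the image under $g$ of their law given $\eta$. Condition on these spins and on the spins outside the interior of $B_b(x)$, and apply Theorem~\ref{t:influence}. If $r_0\ge r(\Lambda)$, the oscillation of $\frac16\sum_g\E'[f\mid g\eta]$ is at most $C\Lambda^{-2-\delta}$.

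The constants $C$ in these two bounds are absolute. Choose $\Lambda$ so that the bounds are at most $\frac12\Lambda^{-1-\theta}$ and $\frac12\Lambda^{-2-2\theta}$. Then choose $r_0$. Finally choose $\varepsilon$ so that the right side of \eqref{e:off} is at most $\frac14\Lambda^{-2-2\theta}$. None of these choices depends on $k$.
\end{proof}

\subsection{Coupling with percolation}

\begin{proof}[Proof of Theorem~\ref{t:stable}]
Let $c\equiv\theta/4$, assume $L$ is large, and let $r=r_k$ be the largest scale with $r\le L^{1-c}$.

On a torus, first fix the periodic or antiperiodic conditions. They are invisible in any embedded hexagon, so the results above apply. By \eqref{e:mixing}, the $s$-derivative of the logarithm of the partition function of $sV$ depends on these conditions only through an error $O(L^2e^{-L/C})$. The partition functions agree at $s=0$. So the conditions can be coupled to agree under $\PP_V$ and $\PP_0$, except with exponentially small probability.

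Cover the torus, a neighborhood of $LD$, or $B_{3L}$ by a grid of $O(L^2/r^2)$ parallelograms, with sides in $[r/2,r]$ and angles in $[\pi/3,2\pi/3]$. The grid lines, together with $\partial(LD)$, form a $k$-thin set. Divide the cells into a bounded number of classes, so that cells of one class are at distance at least $10r$. Switch off the interaction one class at a time.

For a given class, surround each cell by a hexagon of radius $3r$ centered in the cell. These hexagons are disjoint. Let $Y$ record their pairings and all spins outside their interiors. Lemma~\ref{l:switch} applies to every bounded function of $Y$. Hence the laws of $Y$ before and after this step differ in total variation by at most
\[
C(L/r)^2r^{-\theta}\le CL^{-c}.
\]
Couple the two measures so that $Y$ agrees outside an event of this probability. When it agrees, the loops not contained in a hexagon correspond bijectively. Corresponding loops differ only by replacing arcs inside hexagons with arcs having the same endpoints. They are thus homotopic and within distance $6r$. The pairing and the boundary colors of a hexagon also determine which boundary sites are joined by monochromatic paths inside it, so monochromatic paths can be rerouted in the same way.

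Compose these boundedly many couplings. The last measure is $\PP_0$; in the plane, it agrees with $\PP_0$ on $B_{2L}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dimers}]
Under $\PP_0$, the rescaled loops in a Jordan domain with monochromatic boundary converge to nested $\CLE_6$, in the Hausdorff metric on sets of loops \cite{CN,CN2}. Theorem~\ref{t:stable}a transfers this to $\PP_V$. It also gives the statement on tori.

By Theorem~\ref{t:stable}b, a crossing probability under $\PP_V$ lies, up to $o(1)$, between the percolation crossing probabilities of a slightly longer and thinner rectangle and a slightly shorter and wider one. Cardy's formula follows from Smirnov's theorem \cite{Smi} and the continuity of the formula in the rectangle.

For (a) take $q=2$ in the correspondence of \S\ref{ss:fisher}. The logarithm of the weight of a pair of matchings is a sum over triangles of $\T$ of terms depending on the spins at their corners. Let $V$ be the sum of these terms over a fundamental domain of $n\T$, averaged over the three rotations. On a torus the four boundary conditions of a layer are the four winding classes of a matching. For (b) take $q=n=1$ and $V=\frac\beta2\sum_{y\sim0}\sigma_0\sigma_y$.
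\end{proof}

\section{Reduction to four strands}\label{s:four}

The rest of the paper concerns the uniform measure only. An \emph{$m$-annulus} consists of two Jordan polygons $K\subset\Omega$ made of triangles of $\T$, with $0$ in the interior of $K$, together with edges $x_1,\dots,x_m$ of $\partial K$ and $y_1,\dots,y_m$ of $\partial\Omega$ in counterclockwise order. We give $\Omega\setminus K$ the uniform measure with these $2m$ defects. A configuration is \emph{crossing} if each strand joins some $x_j$ to some $y_l$. We always assume
\[
K\subseteq B_\rho,\qquad B_{\lambda\rho}\subseteq\Omega\subseteq B_{\Lambda\rho},\qquad\lambda\ge2.
\]
From now on $O(\cdot)$ has absolute constants. We write $o(1)$ for a quantity that tends to zero as $\rho\to\infty$ with $\Lambda$ fixed, uniformly over such annuli.

A crossing configuration of a $4$-annulus joins $x_j$ to $y_{j+k}$ for some $k$ modulo $4$. Define
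\[
U(\Omega,K)\equiv\E\big[(-1)^k;\ \text{crossing}\big].
\]
A rotation of $K$ is understood to carry the labels $x_j$ with it. Put $\omega\equiv e^{2\pi i/3}$.

\begin{prop}\label{p:four}
$U(\Omega,K)+U(\Omega,\omega K)+U(\Omega,\omega^2K)=O(\lambda^{-2-\delta})+o(1)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:influence}]
Replacing $r$ by $r+1$ and averaging over the new boundary colors, we may assume that $\eta$ and $\eta'$ agree on $\partial B_r$. They then differ only in their pairings. After averaging over color reversal, the interfaces in $B_R\setminus B_r$ are uniform among all configurations whose defects are the bichromatic boundary edges. We use the same configuration for $\eta$ and $\eta'$.

Follow every strand from $\partial B_R$ until it returns or reaches $\partial B_{R_j}$, where $R_j\equiv\lfloor2^{-j}R\rfloor$. Stop at the first $j\ge1$ for which at most four strands reach $\partial B_{R_j}$. Let $\Omega$ be the component of unrevealed triangles containing $B_{R_j}$.

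Next follow the strands from $\partial B_r$ outward in the same way. Stop at the first $i\ge1$ for which at most four reach $\partial B_{2^ir}$. Let $K$ be the union of $B_r$, the triangles revealed in this second exploration, and those they cut off from $\partial B_{2^ir}$. Both $K$ and $\Omega$ are edge-connected with edge-connected complements, so they are Jordan polygons.

Abandon the procedure if it cannot finish with $2^{i+1}r\le R_j$. Failure to stop at a given radius requires six crossing interfaces. By (L3) and \eqref{e:arms}, a given pair $(i,j)$ therefore has probability $O(2^{-(2+2\delta)(i+j)})$, and abandonment has probability $O(\log(R/r)\,(r/R)^{2+2\delta})$. The two explorations are independent as long as they stay in their own annuli. When $\eta$ is rotated, the law of the outer one is unchanged and the law of the inner one is rotated. We couple the three rotations accordingly.

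Given the explorations, $f$ depends only on the pairing of the tips on $\partial\Omega$. Each of $\eta,\eta'$ induces a non-crossing pairing of the tips on $\partial K$. The two values of $f$ agree unless there are four tips on each boundary, the two induced pairings differ, and the configuration in $\Omega\setminus K$ is crossing. In that case their difference is $(-1)^k$ times a number in $[-1,1]$ that is determined by the explorations and is the same for the three rotations. By (L2) and Proposition~\ref{p:four}, the total contribution is at most
\[
C\sum_{i,j}2^{-(2+2\delta)(i+j)}\Big[(2^{i+j}r/R)^{2+\delta}+o(1)\Big]\le C(r/R)^{2+\delta}+o(1).
\]
For $r\ge r(\Lambda)$ the last term is at most $\Lambda^{-2-\delta}\le(r/R)^{2+\delta}$.
\end{proof}

\section{Holomorphic observables in an annulus}\label{s:obs}

We prove Proposition~\ref{p:four} by finding the leading term of $U$. The argument is an induction on the number of strands. One outer defect is moved into the bulk, where a suitable expectation becomes a holomorphic function of its position. Near $K$ this function is given by the same problem with one strand fewer.

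\subsection{Winding phases}

Let $\phi$ map $\Omega$ conformally onto the unit disc, with $\phi(0)=0$ and $\phi'(0)>0$, and put $w_j\equiv\phi(y_j)$. By Schwarz's lemma $\phi'(0)=O(1/\lambda\rho)$. By Koebe's distortion theorem, for $a,b\in B_{\rho'}$ with $\rho'\le\lambda\rho/4$, the three ratios
\begin{equation}\label{e:koebe}
\frac{\phi(a)}{\phi'(0)a},\qquad\frac{a\phi'(a)}{\phi(a)},\qquad
\phi'(0)\,\frac{1/\phi(a)-1/\phi(b)}{1/a-1/b}
\end{equation}
have single-valued logarithms of size $O(\rho'/\lambda\rho)$.

Consider $m$ disjoint curves in $\Omega\setminus K$ starting at $x_1,\dots,x_m$. Let points $v_1,\dots,v_m$ travel along their images under $\phi$. Let $\Theta$ and $\Xi$ be the total increments of
\[
\arg\prod_{j<l}\Big(\frac1{v_j}-\frac1{v_l}\Big)^2
\qquad\text{and}\qquad\arg\prod_jv_j .
\]
They do not depend on the speeds of the points, since the curves are disjoint. Define
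\[
W\equiv e^{-i\Theta/6},\qquad\widetilde W\equiv e^{i\Theta/6+i(m-1)\Xi/3}.
\]

The sum $\Upsilon\equiv\Theta+(m-1)\Xi$ is the increment of the argument of $\prod_{j<l}(v_j-v_l)^2/(v_jv_l)$. Each factor is negative when the $v_j$ lie on the unit circle. All systems of disjoint simple curves from the $x_j$ to $\partial\Omega$ are isotopic, if their outer ends may slide. Hence $\Upsilon$ has the same value for all of them, and for such systems
\begin{equation}\label{e:partner}
\widetilde W=e^{i\Upsilon/3}\,W.
\end{equation}

Put $Z_m\equiv\E[W;\ \text{crossing}]$. When $m=4$ we have $W=e^{-i\Upsilon/6}e^{i\Xi/2}$. Sliding every outer end to the next marked point increases $k$ by $1$ and $\Xi$ by $2\pi$. Therefore
\begin{equation}\label{e:UZ}
U=e^{i\Theta_0/6}Z_4,
\end{equation}
where $\Theta_0$ is the value of $\Theta$ for any system joining each $x_j$ to $y_j$. Finally put
\begin{equation}\label{e:Psi}
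h_m\equiv\frac{m(m-1)}6,\qquad
\Psi_m\equiv\phi'(0)^{h_m}\prod_{j<l\le m}|w_j-w_l|^{1/3}=O\big((\lambda\rho)^{-h_m}\big).
\end{equation}
Thus $(h_1,h_2,h_3,h_4)=(0,\frac13,1,2)$.

\begin{prop}[implies Proposition~\ref{p:four}]\label{p:expansion}
For $1\le m\le4$ there are numbers $c_m(K)=O(\rho^{h_m})$, depending only on $(K,x,\rho)$ and unchanged when $K$ is rotated by $\omega$, such that
\begin{align*}
Z_m&=c_m(K)\,\Psi_m+O(\lambda^{-h_m-\delta})+o(1)\qquad(m\le3),\\
U&=2\real\big[e^{i\Theta_0/6}c_4(K)\big]\,\Psi_4+O(\lambda^{-2-\delta})+o(1).
\end{align*}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p:four}]
We may assume $\lambda$ is large. Rotate $K$ continuously through the angle $2\pi/3$, dragging along a system of curves that defines $\Theta_0$. The product defining $\Theta$ is homogeneous of degree $-12$. By \eqref{e:koebe}, $\Theta_0$ increases by $8\pi+O(1/\lambda)$. So $e^{i\Theta_0/6}$ is multiplied by $\omega^2(1+O(1/\lambda))$, and the three leading terms sum to $O(\lambda^{-3})$.
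\end{proof}

Proposition~\ref{p:expansion} holds for $m=1$ with $c_1=1$, since $Z_1=\Psi_1=1$. For the rest of the section let $m\in\{2,3,4\}$, and assume it for $m-1$. Given the bound on $c_m$, the expansions are trivial for bounded $\lambda$, so we take $\lambda$ large.

\subsection{Holomorphicity}

Replace the defect $y_m$ by a variable edge $z$ of $\Omega\setminus K$. Call a configuration crossing if each strand joins some $x_j$ to one of $y_1,\dots,y_{m-1},z$. Define
\[
Z(z)\equiv\E[W;\ \text{crossing}],\qquad\widetilde Z(z)\equiv\E[\widetilde W;\ \text{crossing}],
\]
so that $Z(y_m)=Z_m$. With $w=\phi(z)$ and $p(w)\equiv\prod_{j<m}|w-w_j|^{1/3}$, put
\begin{equation}\label{e:H}
H(w)\equiv\frac{|w|^{(m-1)/3}Z(z)}{p(w)},\qquad\widetilde H(w)\equiv\frac{\widetilde Z(z)}{p(w)}.
\end{equation}

\begin{lem}\label{l:hol}
Take a sequence of $m$-annuli with $\rho\to\infty$ and $\Lambda$ fixed, along which $\lambda$, the maps $\phi^{-1}/\rho$, and the points $w_1,\dots,w_m$ converge. If two of the limit points coincide, then $Z_m\to0$. Otherwise, along a subsequence, $H$ and $\widetilde H$ converge locally uniformly to continuous functions on the limit of
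\[
\{\tfrac32\rho\,\phi'(0)<|w|\le1\}\setminus\{w_1,\dots,w_{m-1}\}.
\]
In the interior, the limit of $H$ is holomorphic and that of $\widetilde H$ is antiholomorphic.
\end{lem}

\begin{proof}
Let $\chi(w)\equiv\prod_{j<m}(1/w-1/w_j)$. Locally fix branches of $\arg\chi$ and $\arg w$, and set
\[
X\equiv We^{(i/3)\arg\chi(w)},\qquad
\widetilde X\equiv\widetilde We^{-(i/3)\arg(w^{m-1}\chi(w))},
\]
with $X=\widetilde X=0$ for non-crossing configurations. The strands ending at $y_1,\dots,y_{m-1}$ cut the annulus into simply connected pieces. Compute $\Theta$ and $\Xi$ by moving the points along these strands first. This shows that, given these strands, $X$ and $\widetilde X$ do not depend on the last strand, and stay constant as $z$ moves within its piece.

\smallskip\noindent\emph{Equicontinuity.}
Fix the strands ending at $y_1,\dots,y_{m-1}$, and let $x_l$ be the inner defect they miss. If $z$ and $x_l$ are joined by a chain of unused triangles, then by (L1) these strands have the same probability as under the measure without the defects $z$ and $x_l$. Otherwise they have probability zero. So $\E X$ and $\E\widetilde X$ are sums over $l$ of expectations under measures that do not depend on $z$. The integrands are bounded by $1$, and they agree at $z$ and $z'$ unless a strand meets a chosen chain of triangles from $z$ to $z'$.

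At an interior point, a strand meets a small disc with small probability, by (L3) and the bound on $\pi_1$.

Next let $\zeta$ be a point of the unit circle other than $w_1,\dots,w_{m-1}$, and fix $b>0$ so small that these points lie outside $\{|w-\zeta|\le2b\}$. A strand whose image comes within $a\ll b$ of $\zeta$ crosses the half-annulus $\{a<|w-\zeta|<b\}$ twice. Between the two crossings there is a monochromatic path of interior sites. By the length--area inequality \cite[\S2.2]{Pom}, some arc $\{|w-\zeta|=s\}$ with $2a<s<\sqrt a$ has a preimage of length $O(\Lambda\rho/\sqrt{\log(1/a)})$, and the path meets this preimage. By Beurling's estimate the path has diameter at least $c(b,\Lambda)\rho$; the same estimate shows that the images of single triangles are uniformly small. By (L3) and the bound on $\pi_1$, the probability of such a path tends to zero as $\rho\to\infty$ and then $a\to0$.

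This gives asymptotic equicontinuity, and hence subsequential limits. If two of the points $w_1,\dots,w_m$ merge, their strands both cross such a half-annulus in any crossing configuration. The same bound then gives $Z_m\to0$.

\smallskip\noindent\emph{The local identity.}
Let $z_0,z_1,z_2$ be the sides of an interior triangle, in counterclockwise order. Fix the configuration outside the triangle. Either one or three curves arrive at its sides. For each $l$ there is exactly one way to fill in the triangle so that $z=z_l$; let $X_l$ be the resulting value of $X$. We claim that
\begin{equation}\label{e:local}
X_0+\omega X_1+\omega^2X_2=0.
\end{equation}
Suppose one curve arrives, or three arrive and two of them are joined to each other outside. Then either none of the three configurations is crossing, or they share the strands ending at $y_1,\dots,y_{m-1}$. In both cases the $X_l$ are equal, and \eqref{e:local} holds.

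Otherwise three branches lead to three different defects. In configuration $l$, branch $l$ ends at $z_l$ and the other two are joined. All $X_l$ vanish unless exactly one branch, say branch $0$, leads to an outer defect. Then $X_0=0$, and configurations $1$ and $2$ are both crossing or both not.

Suppose they are crossing. Let two points travel along branches $1$ and $2$ to the triangle. One stops there and the other leaves along branch $0$. As motions of unordered sets, the two configurations differ only inside the triangle. Choose coordinates in which its center is $0$ and $z_l=\omega^l$, and move the stopping point to the center, which does not change $X$. In configuration $1$ the pair moves from $(\omega,\omega^2)$ to $(0,1)$, so the argument of their difference increases by $\pi/2$. In configuration $2$ it moves to $(1,0)$, and the argument decreases by $\pi/2$. Thus $\Theta_1-\Theta_2=2\pi$ and $\Xi_1=\Xi_2$. So $X_1=e^{-\pi i/3}X_2=-\omega X_2$, which is \eqref{e:local}.

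The same computation gives \eqref{e:local} for the complex conjugates of the $\widetilde X_l$. Hence $\E X$ and $\overline{\E\widetilde X}$ have vanishing discrete contour integrals around all small lattice cycles. By Morera's theorem their limits are holomorphic. Dividing them by $\chi^{1/3}$ and $(w^{m-1}\chi)^{1/3}$ gives $H$ and the conjugate of $\widetilde H$.
\end{proof}

\subsection{Values near the inner boundary}

\begin{lem}\label{l:inner}
For edges $z$ within distance $1$ of the circle $|z|=2\rho$,
\[
Z(z)=g(z)\,\Psi_{m-1}+O(\lambda^{-h_{m-1}-\delta})+o(1).
\]
Here $g(z)=O(\rho^{h_{m-1}})$ depends only on $(K,x,\rho,z)$, and is unchanged when $K$ and $z$ are both rotated by $\omega$.
\end{lem}

\begin{proof}
For $i\ge2$, follow the strands from $x_1,\dots,x_m$ until they end or reach $\partial B_{2^i\rho}$. Let $\rho'=2^i\rho$ be the first radius that they do not all reach. By (L1), for $s\le\lambda\rho/2$ the configuration in $B_s\setminus K$ is uniform among those with defects $x_1,\dots,x_m,z$ and arbitrary defects on $\partial B_s$. These laws are consistent in $s$ and do not involve $\Omega$. They define the exploration in the whole plane, and we use that version for radii beyond $\lambda\rho/4$. We claim that
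\begin{equation}\label{e:tail}
\PP(\rho'>s)\le C(\rho/s)^{h_{m-1}+2\delta}.
\end{equation}

If all $m$ strands reach $\partial B_s$, then the curve starting at $z$ also reaches $\partial B_s$, and it avoids their initial pieces. For $m=3$ there are four inner defects and four crossings, so (L3) and the bound on $\pi_4$ give \eqref{e:tail}. For $m=2,4$, fix the $m$ initial pieces. Adding a chain from $z$ to $\partial B_s$ that avoids them shows that they have the same probability when the defect $z$ is absent. The number of inner defects is then even, and (L3) gives the bound $C\pi_m(2\rho,s)$. This proves \eqref{e:tail}, since $h_1=0$ and $h_3=1$.

If two of the $x_j$ have been joined when we stop, the configuration is not crossing; set $u\equiv0$. Otherwise one strand has ended at $z$, and the others have tips $x'_1,\dots,x'_{m-1}$ on $\partial B_{\rho'}$. Let $K'$ be the union of $K$, the revealed triangles, and the triangles they cut off. If $\rho'\le\lambda\rho/4$, then by (L2) what remains is the $(m-1)$-annulus $\Omega\setminus K'$.

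Compute $\Theta$ by first moving the points along the revealed pieces. During the remaining motion one point rests at $w=\phi(z)$. The remaining increment is the value of $\Theta$ for the new annulus, plus twice the increments of $\arg(1-w/v_j)$ for $j<m$. Since $K'$ is connected and contains $0$ and $z$, the function $\arg(1-w/v)$ has a single-valued branch on $\phi(\Omega\setminus K')$. It is the principal branch outside $\phi(B_{\rho'})$, and it is $O(1/\lambda)$ on the unit circle.

Let $\Theta_{\rm in}$ be the increment along the revealed pieces, computed with the identity map in place of $\phi$. Set
\[
u\equiv\exp\Big\{-\tfrac i6\Theta_{\rm in}+\tfrac i3\sum_{j<m}\arg(1-z/x'_j)\Big\}.
\]
By \eqref{e:koebe} and \eqref{e:tail},
\[
Z(z)=\E\Big[u\,\big(1+O(\rho'/\lambda\rho)\big)\,Z_{m-1}(\Omega,K');\ \rho'\le\lambda\rho/4\Big]+O(\lambda^{-h_{m-1}-2\delta}).
\]
By induction, $Z_{m-1}(\Omega,K')=c_{m-1}(K')\Psi_{m-1}+O((\rho'/\lambda\rho)^{h_{m-1}+\delta})+o(1)$. By \eqref{e:tail}, the moment of $\rho'/\rho$ of order $h_{m-1}+\delta$ is bounded. The lemma follows with $g(z)\equiv\E[u\,c_{m-1}(K')]$, where the expectation is over the whole-plane exploration.
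\end{proof}

\subsection{Laurent expansion}

\begin{proof}[Proof of Proposition~\ref{p:expansion}]
Extend $g$ to the circle $|z|=2\rho$ by taking the nearest edge, and define
\[
c_m(K)\equiv(2\rho)^{(m-1)/3}\oint_{|z|=2\rho}g(z)\,\frac{dz}{2\pi iz}.
\]
This is invariant under rotation by $\omega$. It is $O(\rho^{h_m})$, since $h_m=h_{m-1}+(m-1)/3$.

It suffices to prove the expansions in the limit along a sequence as in Lemma~\ref{l:hol}, with $c_m(K)/\rho^{h_m}$ also convergent. If two limit points coincide, then both $Z_m$ and $c_m\Psi_m$ tend to zero. Otherwise write $H$ and $\widetilde H$ for the limit functions, and expand
\[
H(w)=\sum_{k\in\mathbb Z}H_kw^k.
\]
Both functions are bounded by $1/p(w)$, whose singularities are integrable. By dominated convergence, their Laurent coefficients are the Fourier coefficients of their boundary values.

Let $\gamma$ be the image of the circle $|z|=2\rho$. By \eqref{e:koebe}, on $\gamma$ we have $|w|=O(1/\lambda)$. Moreover $|w|/(2\rho\phi'(0))$, $p(w)$, and the ratio of $dw/w$ to $dz/z$ are all $1+O(1/\lambda)$. Lemma~\ref{l:inner} gives $H=O(\lambda^{-h_m})$ on $\gamma$, and integration over $\gamma$ yields
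\begin{equation}\label{e:modes}
p(w_m)H_0=c_m\Psi_m+O(\lambda^{-h_m-\delta}),\qquad
\sum_{k<0}|H_k|=O(\lambda^{-h_m-1}).
\end{equation}
It remains to treat the coefficients with $k>0$.

Suppose $m\le3$. By \eqref{e:partner}, on the unit circle $\widetilde H$ is a unimodular constant times $H$. Since $w^k=\bar w^{-k}$ there, $|H_k|$ is the modulus of the coefficient of $\bar w^{-k}$ in the antiholomorphic function $\widetilde H$. Computing this coefficient on $\gamma$ gives
\[
\sum_{k>0}|H_k|\le C\lambda^{-1}\sup_\gamma|\widetilde Z|.
\]
For $m=2$ this is $O(\lambda^{-1})$. For $m=3$, a crossing configuration has two strands crossing $B_{\lambda\rho}\setminus B_{3\rho}$, which surrounds four defects. So $\sup_\gamma|\widetilde Z|=O(\lambda^{-2\delta})$, by (L3) and \eqref{e:arms}. In both cases the sum is $O(\lambda^{-h_m-\delta})$. The Laurent series thus converges absolutely on the unit circle, and $Z_m=p(w_m)H(w_m)$ has the stated expansion.

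Suppose $m=4$. For $z\in\partial\Omega$ we have $\overline W=e^{i\Upsilon/3}e^{-i\Xi}\,W$. The factor $e^{-i\Xi}$ depends only on the endpoints of the strands, and is a constant times $1/w$. Hence on the unit circle
\[
\overline{H(w)}=\sigma H(w)/w,\qquad\text{where }|\sigma|=1\text{ and }\sigma/w_4=e^{i\Theta_0/3}.
\]
Comparing coefficients gives $H_{1-k}=\overline{\sigma H_k}$. With \eqref{e:modes} this yields
\[
H(w_4)=H_0+e^{-i\Theta_0/3}\,\overline{H_0}+O(\lambda^{-3}).
\]
Multiply by $e^{i\Theta_0/6}p(w_4)$, and use \eqref{e:UZ} and \eqref{e:modes}. This is the stated expansion of $U$.
\end{proof}

\end{document}
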